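\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cone{\operatorname{cone}}
\def\spn{\operatorname{span}}
\def\lt{\operatorname{light}}
\def\one{\mathbf{1}}

\title{Vertex enumeration, colorful solutions, and random minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vertex enumeration problem asks for the vertices of a polytope described by $m$ linear inequalities. How fast they can be produced, in terms of $m$ and of their number $n$, is an old question. For unbounded polyhedra, finding a vertex missing from a given list is NP-hard. For polytopes, the classical methods can spend an exponential time on a small output.

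We prove that, for every $\gamma>0$, a randomized algorithm produces all vertices of a polytope within time $2^{O((m+n)^\gamma)}$, up to a factor polynomial in the size of the input. There is no assumption on the dimension or on the degeneracy, and the same holds for the facets of a convex hull. In order to know when to stop, the algorithm needs an upper bound on $n$; we are not able to remove this requirement. As observed by Meunier and Sarrabezolles, a vertex missed by a family of faces is a colorful solution of a linear system. We show that the missing vertices and the inequalities cutting them off cannot both be colorful for many almost disjoint colors. A consequence for NP-hardness reductions is also given.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

The largest possible number of vertices of a polytope has been known since 1970.

\begin{theorem}[Upper bound theorem~\cite{McM70}]
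A $d$-dimensional polytope with $m$ facets has at most
$$\binom{m-\lceil d/2\rceil}{\lfloor d/2\rfloor}+\binom{m-\lfloor d/2\rfloor-1}{\lceil d/2\rceil-1}$$
vertices, and this bound is attained.
\end{theorem}

When the dimension is part of the input, an algorithm listing the vertices must therefore be judged against the size of its output. Whether it can be efficient in this sense is a basic question of polyhedral computation, see Dyer~\cite{Dye83} and the survey by Kaibel and Pfetsch~\cite{KP03}. By polarity, it is also the question of computing the facets of the convex hull of a finite set.

Algorithms that are polynomial in the input and the output are known for simple polytopes~\cite{AF92}, for simplicial polytopes~\cite{BFM98}, and for $0/1$-polytopes~\cite{BL98}. The general methods are governed by other quantities: the bound of the theorem above~\cite{Cha93}, the number of feasible bases~\cite{AF92}, or the number of faces~\cite{Sei86}. These can be exponential in the number of vertices and facets. For instance, the join of $t$ squares has $4t$ vertices, $4t$ facets, and $10^t$ faces. Avis, Bremner, and Seidel~\cite{ABS97} and Bremner~\cite{Bre99} built polytopes that defeat the main families of algorithms. Joswig and Ziegler~\cite{JZ04} reduced the problem to a homology computation, and Allamigeon, Id-Sahra, and Strub~\cite{AIS26} recently studied the certification of lists of vertices. On the negative side, Khachiyan, Boros, Borys, Elbassioni, and Gurvich~\cite{KBBEG08} proved that deciding whether a list of vertices of an \emph{unbounded} polyhedron is incomplete is NP-complete.

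Two difficulties are mixed in this question: finding the vertices, and knowing that none is left. The following problem isolates the first one.\\

\noindent{\sc Vertex Enumeration with a Bound}\\
{\bf Input.} A system of $m$ rational linear inequalities describing a polytope, and an integer $n$ such that this polytope has at most $n$ vertices.\\
{\bf Task.} List the vertices of the polytope.\\

None of the methods above benefits from the knowledge of $n$. We are not aware of any earlier bound of the form $2^{(m+n)^{o(1)}}$ for this problem, even when all vertices but one are given.

Our problem is related to colorful linear programming. Meunier and Sarrabezolles~\cite[Section 5.2]{MS18} consider a polytope whose nonnegative variables are partitioned into colors, and for each color the face on which this color is not used. They observe that the vertices lying on none of these faces are the solutions using every color, and they deduce a hardness result for projections. The same situation appears in our analysis: a face whose vertices are all known is a color that every missing vertex has to use.

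\subsection{Main contributions}\mbox{}

\bigskip
\noindent{\bf ``The vertices of a polytope can be produced in time $2^{(m+n)^{o(1)}}$''.}
\smallskip

This is our main result. It is proved in Section~\ref{sec:algo}.

\begin{proposition}\label{prop:main}
For every $\gamma>0$, there is a randomized algorithm for {\sc Vertex Enumeration with a Bound} whose running time is $2^{O((m+n)^\gamma)}$ times a polynomial in the size of the system. It outputs only vertices, and it outputs all of them with probability at least $1-2^{-n}$.
\end{proposition}

If no bound is supplied, all vertices still appear within this expected time, $n$ being now their true number. In that case the algorithm does not detect that it has finished. We thus fall short of the same bound for the problem of \emph{deciding} whether a list of vertices is complete. Remark~\ref{rk:open} states what is missing.

\bigskip
\noindent{\bf ``Missing vertices and separating inequalities cannot both be very colorful''.}
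\smallskip

This structural result is stated in Section~\ref{sec:colors} and proved in Section~\ref{sec:proof}. It plays the role that the existence of a frequent variable plays in the dualization algorithm of Fredman and Khachiyan~\cite{FK96}.

\bigskip
\noindent{\bf ``A hardness reduction has to create many vertices''.}
\smallskip

In Section~\ref{sec:complexity}, we show that a reduction from {\sc Sat} to the incompleteness of a list of vertices of a polytope cannot keep the number of missing vertices polynomial in the number of satisfying assignments, unless {\sc Sat} has randomized subexponential algorithms.

\section{Links with colorful solutions}\label{sec:colors}

We work with cones. A \emph{configuration of size at most $N$} consists of a family $F$ of linear forms on a finite-dimensional real vector space and of two families $V$ and $M$ of vectors, each family having at most $N$ members. Setting
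$$P=\{p:\ f(p)\geq0\mbox{ for all }f\in F\}\qquad\mbox{and}\qquad Q=\cone(V),$$
we require that $P=\cone(V\cup M)$, and that $M$ be nonempty and disjoint from $Q$. The vectors of $V$ are the known generators of $P$ and those of $M$ are the missing ones. Redundant forms and vectors are allowed, and $P$ may contain lines. We denote by $P^*$ and $Q^*$ the cones of the linear forms that are nonnegative on $P$ and on $Q$. By Farkas' lemma, $P^*=\cone(F)$.

A form $g\in F$ is a \emph{primal color} if $g(x)>0$ for all $x\in M$. In other words, the face of $P$ defined by $g$ is entirely known, and this is the situation of~\cite{MS18}. A vector $w\in V$ is a \emph{dual color} if for every $x\in M$ there is a $c>0$ such that $x+cw\in Q$. Every form of $Q^*$ that is negative on a missing generator is then positive on $w$.

A form $f\in F$ and a vector $v\in V$ are \emph{adjacent} if $f(v)>0$. A nonempty subfamily $G$ of $F$ is \emph{$\varepsilon$-sparse} if each vector of $V$ is adjacent to at most $\varepsilon|G|$ of its members. A nonempty subfamily $W$ of $V$ is \emph{$\varepsilon$-sparse} if each form of $F$ is adjacent to at most $\varepsilon|W|$ of its members.

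\begin{proposition}\label{prop:colors}
Let $r\geq5$ be an integer, let $N$ be large enough with respect to $r$, and let $\varepsilon=N^{-6/r}$. No configuration of size at most $N$ has both an $\varepsilon$-sparse family of primal colors and an $\varepsilon$-sparse family of dual colors.
\end{proposition}

We first explain how this proposition yields an algorithm.

\section{Random minors}\label{sec:algo}

The algorithm passes to random faces and to random quotients until a missing vertex can be detected by linear programming. It is modeled on Karger's contraction algorithm~\cite{Kar93}. The moves that lose all missing vertices are colors, and Proposition~\ref{prop:colors} ensures that they are rare on at least one side.

\subsection{Minors}

After homogenization, the polytope is a pointed cone $C$ described by a family $F_0$ of $m+1$ linear forms. Let $U$ be the set of its vertices, seen as generators of the extreme rays of $C$, and let $V_0\subsetneq U$ be those already found. We look for a new one. Fix an integer $r\geq5$ with $6/r<\gamma$. Let $N$ be the larger of $m+2n+1$ and the threshold of Proposition~\ref{prop:colors}, and set $\varepsilon=N^{-6/r}$.

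A \emph{minor} is a pair of sets $Z\subseteq F_0$ and $A\subseteq V_0$ such that every form of $Z$ vanishes on $A$. Let $L$ be the subspace on which the forms of $Z$ vanish. The \emph{graph} of the minor is bipartite. One side consists of the forms of $F_0$ vanishing on $A$, the other side is $V_0\cap L$, and $fv$ is an edge when $f(v)>0$. Define
$$P=(C\cap L)+\spn A,\qquad Q=\cone(V_0\cap L)+\spn A,\qquad M=(U\cap L)\setminus Q.$$
The cone $P$ is the set of points of $L$ on which the forms of the graph are nonnegative. Indeed, adding a large multiple of $\sum_{a\in A}a$ to such a point puts it in $C$. The minor is \emph{alive} if $P\neq Q$. Since $C\cap L$ is a face of $C$, this is equivalent to $M\neq\varnothing$. In this case, the forms of the graph, the family $(V_0\cap L)\cup(-A)$, and $M$ make a configuration of size at most $N$ in the space $L$. The initial minor $(\varnothing,\varnothing)$ is alive.

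To \emph{play} a node of the graph is to add it to $Z$ or to $A$. In the graph, this deletes its neighbors. A node is \emph{safe} if playing it gives a minor that is alive. The equality $P=Q$ is preserved by any play, so an unsafe node remains unsafe until it is deleted. In a minor that is alive, an unsafe form is a primal color, because a vector of $M$ on which it vanished would still be missing after the play. An unsafe vector $w$ is a dual color, because $M\subseteq Q+\R w$.

The \emph{test} of a minor checks by linear programming whether the lineality space of $P$ is contained in $Q$, and whether $P\subseteq\spn Q$. The test \emph{succeeds} if one of these inclusions is false. It provides then a point of $P\setminus Q$. Adding a large multiple of $\sum_{a\in A}a$, we get a point of $C\cap L$ that is not in $Q$, hence not in $\cone(V_0)$. This point can be written in polynomial time as a nonnegative combination of extreme rays of $C$, see~\cite{Sch86}, and one of them is a new vertex.

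\begin{lemma}\label{lem:test}
If a minor is alive and its test does not succeed, then each side of its graph contains a safe node having a neighbor.
\end{lemma}

\begin{proof}
We work in $\spn P=\spn Q$, modulo the common lineality space of $P$ and $Q$. The cones $Q\subsetneq P$ are then pointed and full-dimensional, so the dimension is at least $2$. Some $x\in M$ generates an extreme ray of $P$. It lies on a facet of $P$, which is defined by a form $f$ of the graph. This form is safe, and it has a neighbor since $Q$ is full-dimensional. Next, some facet inequality of $Q$ is violated by $x$. This facet contains a vector $v$ of the graph that is not in the lineality space. Thus $v$ has a neighbor, and it is safe since $x\notin Q+\R v$.
\end{proof}

\subsection{The algorithm}

A \emph{state} is a minor in which some nodes are marked. Set $K=100/\varepsilon$. Let $S$ be a side of the graph in which some unmarked node has a neighbor. We denote by $\sigma_S$ the least integer power of two such that every node of the other side has at most $\sigma_S$ unmarked neighbors. We denote by $D_S$ the set of the nodes of the other side having more than $\sigma_S/2$ unmarked neighbors. An unmarked node of $S$ is \emph{frequent} if it has at least $|D_S|/K$ neighbors in $D_S$.\\

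\noindent{\bf One trial}
\begin{itemize}
\item Start with the initial minor and with no marked node.
\item Repeat $O(K\log^2N)$ times, with a large enough constant: run the test, and stop if it succeeds or if on some side no unmarked node has a neighbor; otherwise choose uniformly at random a side $S$ and one of the following operations, and perform it.
\begin{enumerate}
\item Play a uniformly random node of $S$.
\item Mark all frequent nodes of $S$.
\item Play uniformly random unmarked nodes of $S$ until at least a fraction $1/K$ of $D_S$ has been deleted. Then go back to one of the distinct minors visited during this run, chosen uniformly at random.
\end{enumerate}
\end{itemize}\bigskip

Playing a node twice has no effect. Operation (3) can therefore be implemented with a random permutation, and it visits at most $N+1$ minors. A trial takes polynomial time.

\subsection{Complexity analysis}

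A state is \emph{good} if its minor is alive and its marked nodes are unsafe. The number $\sigma_S$ never increases, and $D_S$ can only shrink as long as $\sigma_S$ is unchanged. We say that there is \emph{progress} between two states if the test succeeds in the second one, or if for some side $S$ the number $\sigma_S$ has decreased or $|D_S|$ has been multiplied by at most $1-1/K$.

\begin{lemma}\label{lem:progress}
From a good state whose test does not succeed, a trial reaches a good state with progress in at most four operations, with probability at least $N^{-O(1)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:test}, the parameters of both sides are defined in every good state whose test does not succeed. Choosing the desired side and operation costs a factor $1/6$ each time.

Consider a side $S$. If it has a safe frequent node, operation (1) makes progress with probability at least $1/N$. Otherwise, operation (2) keeps the state good. Suppose that it makes no progress. Each unmarked node of $S$ has then fewer than $2|D_S|/K$ neighbors in the new set $D_S$. We apply operation (3), with independent choices. Let $u$ be the number of unmarked nodes of $S$ and let $\tau$ be the number of plays. During the run, at least half of $D_S$ is present, so each play deletes in expectation at least $|D_S|\sigma_S/(4u)$ of its nodes. The whole run deletes fewer than $3|D_S|/K$ of them. Therefore
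\begin{equation}\label{eq:tau}
\E\,\tau\leq\frac{12u}{K\sigma_S}.
\end{equation}
Call \emph{accident} the play of an unsafe node at a moment when at most $2\sigma_S/\varepsilon$ unmarked nodes of $S$ are unsafe. By~\eqref{eq:tau}, an accident occurs with probability at most $24/(\varepsilon K)<1/4$.

We apply this first to the side of the forms, and we write $\sigma$ for its parameter. If no accident occurs, the run either ends in a good state with progress, or visits a good state in which the set $G$ of unmarked unsafe forms has more than $2\sigma/\varepsilon$ elements. We go back to this state with probability at least $1/(N+1)$.

In the second case, we apply the same discussion to the side $S$ of the vectors. It only remains to analyze operation (3). Each form of $G$ has at most $\sigma_S$ unmarked neighbors, so by~\eqref{eq:tau} it is deleted with probability at most $12/K$. With probability at least $3/4$, at least half of $G$ is never deleted, and the surviving part of $G$ remains $\varepsilon$-sparse. As long as this holds and the minor is alive, Proposition~\ref{prop:colors} shows that the unmarked unsafe vectors do not form an $\varepsilon$-sparse family. There are thus fewer than $\sigma_S/\varepsilon$ of them, and a first unsafe play would be an accident. With probability at least $1/2$, the run ends in a good state with progress, and we keep this state with probability at least $1/(N+1)$.
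\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Each $\sigma_S$ takes $O(\log N)$ values, and for each of them $|D_S|$ can be multiplied by $1-1/K$ only $O(K\log N)$ times. By Lemmas~\ref{lem:test} and~\ref{lem:progress}, a trial finds a new vertex with probability at least $2^{-O(K\log^3N)}$, which is at least $2^{-O((m+n)^\gamma)}$. Hence $2^{O((m+n)^\gamma)}$ independent trials find one with probability at least $1-2^{-n}/n$. We start with $V_0=\varnothing$ and repeat this search until it fails. At most $n$ searches are made while a vertex is missing.
\end{proof}

\section{Finding another separating inequality}\label{sec:proof}

This section is devoted to the proof of Proposition~\ref{prop:colors}. Suppose for a contradiction that a configuration of size at most $N$ has $\varepsilon$-sparse families $G$ and $W$ of primal and dual colors.

The plan is as follows. We add dual colors to a missing generator so as to get a point $q$ of $Q$, and we write $q$ as a combination of known generators. A typical primal color is concentrated on a small part of this combination. By recombining the colors, we build from a separating inequality another valid inequality of $Q$, which almost vanishes on a random sample of the combination. The forms of $F$ needed to express it have to be concentrated on even smaller parts. This cannot be repeated more than $r$ times.

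We may assume that $P$ spans the space. For two linear forms, $\phi\leq\psi$ means that $\psi-\phi\in P^*$. Logarithms are natural. We set
$$T=N^{1/r},\qquad k=\lfloor T^5\rfloor,\qquad\eta=\frac{1}{20\,(200r)^r},$$
so that $\varepsilon=T^{-6}$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with $r$ fixed, and are uniform over all configurations.

\subsection{Choosing the dual colors}

A \emph{range of complexity $d$} is a set of the form
$$\Big\{f\in F:\ \min_{1\leq a\leq t}f(p_a)>\max_{t<a\leq t'}f(p_a)\Big\},$$
where $1\leq t<t'$ and where the $p_a$'s are nonnegative combinations of vectors of $V\cup M$, with at least one term each and at most $d$ terms in total. Zero coefficients are allowed. Given vectors $w_1,\ldots,w_k$, a set $J\subseteq\{1,\ldots,k\}$ \emph{covers} a set of forms if each of these forms is positive on some $w_j$ with $j\in J$.

The next lemma is an elementary relative of the spread lemma~\cite{ALWZ21}.

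\begin{lemma}\label{lem:sample}
There are vectors $w_1,\ldots,w_k$ in $W$ with the following properties.
\begin{itemize}
\item[(a)] Each form of $F$ is positive on $w_j$ for fewer than $2r$ indices $j$.
\item[(b)] For $d\leq N$, every set covering a range of complexity $d$ has a subset of size at most $6rd$ that covers it.
\end{itemize}
\end{lemma}

\begin{proof}
Draw the $w_j$'s independently and uniformly from $W$. Since $k\varepsilon\leq1/T$, property (a) fails with probability at most $NT^{-2r}=1/N$.

Let us count the ranges of complexity $d\leq N$. There are at most $(2N)^d$ lists of $d$ vectors, and at most $4^d$ ways to cut such a list into consecutive groups and to choose $t$. The $d$ coefficients matter only through the signs of at most $Nd^2$ linear functions $f(p_a)-f(p_{a'})$, which gives at most $(2Nd^2+1)^d$ possibilities. There are thus at most $N^{5d}$ ranges.

Fix a range and order its forms. Suppose that it has an inclusionwise minimal cover of size more than $6rd$. Select repeatedly an index of this cover that covers the first form not yet covered. By minimality, this gives at least $6rd$ distinct indices. For a fixed sequence of $6rd$ distinct indices, the probability that each of them covers the first form left uncovered by the previous ones is at most $\varepsilon^{6rd}$. Property (b) fails therefore with probability at most $\sum_{d\geq1}N^{5d}(k\varepsilon)^{6rd}\leq\sum_{d\geq1}N^{-d}$.
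\end{proof}

We fix such vectors. Multiplying them by positive scalars does not affect (a) and (b). We remove from $G$ the forms adjacent to some $w_j$. This removes at most $|G|/T$ forms, so the new family $G$ is $2\varepsilon$-sparse.

\subsection{Choosing a missing generator}

For $x'\in M$ and $y'\in Q^*$, define
$$\alpha(x')=\prod_{g\in G}g(x')^{1/|G|}\qquad\mbox{and}\qquad\beta(y')=\prod_{j=1}^ky'(w_j)^{1/k}.$$
By definition of the colors, $\alpha(x')$ is positive, and $\beta(y')$ is positive as soon as $y'(x')<0$. Among the pairs with $y'(x')<0$, where $y'$ belongs to a fixed finite generating set of $Q^*$, let $(x_0,y)$ maximize $-y'(x')/(\alpha(x')\beta(y'))$. We rescale $y$, then the forms of $G$ and the $w_j$'s, so that
$$y(x_0)=-1,\qquad g(x_0)=1\mbox{ for all }g\in G,\qquad y(w_j)=1\mbox{ for all }j.$$
The pair is still optimal and the maximum is now $1$. Since $\beta$ is homogeneous and superadditive on $Q^*$, we get
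\begin{equation}\label{eq:gm}
y'(x')\geq-\alpha(x')\beta(y')\qquad\mbox{for all }x'\in M\mbox{ and }y'\in Q^*.
\end{equation}
Let $\bar g$ be the average of the forms of $G$ and let $\bar w$ be the average of the $w_j$'s. Note that $\bar g(\bar w)=0$. We rescale the vectors of $M$ so that $\bar g=1$ on $M$. By the inequality of arithmetic and geometric means, \eqref{eq:gm} gives $y'(x')\geq-y'(\bar w)$. Therefore
\begin{equation}\label{eq:am}
x'+\bar w\in Q\ \mbox{ for all }x'\in M\qquad\mbox{and}\qquad y'+y'(\bar w)\bar g\geq0\ \mbox{ for all }y'\in Q^*.
\end{equation}
In particular, $y+\bar g\geq0$. Our reference form is $\Omega=y+2\bar g$. It satisfies $\Omega\geq\bar g$ and $\Omega(w_j)=1$ for all $j$.

The next lemma modifies $y$ so that the missing generators violating it are all comparable to a single point $\bar x$.

\begin{lemma}\label{lem:homog}
There are a form $\hat y\in Q^*$, a vector $x\in M$, a point $\bar x\in P$, and a constant $\Lambda\geq1$ depending only on $r$, with the following properties.
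\begin{itemize}
\item[(a)] We have $-\bar g\leq\hat y\leq\Lambda\Omega$.
\item[(b)] We have $\hat y(x)=y(x)\leq-1+\eta$, as well as $\Omega(x)\leq2$ and $\Omega(\bar x)\leq2$.
\item[(c)] If $0\leq\chi\leq\Omega$ and if $x'\in M$ satisfies $\hat y(x')<0$, then $\chi(x')\leq\eta+T\chi(\bar x)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a form $\zeta$, let $M_\zeta=\{x'\in M:\ \zeta(x')\leq1\}$. We maintain a form $\zeta\in P^*$ such that
\begin{itemize}
\item $\zeta$ vanishes on some vector of $M$;
\item $\zeta(v)\geq\Omega(v)$ for $v\in V$, and $\zeta(x')\geq\Omega(x')-2$ for $x'\in M$;
\item $y(x')\leq-1+\eta$, and hence $\Omega(x')\leq2$, for $x'\in M_\zeta$.
\end{itemize}
These conditions hold initially for $\zeta=(y+\bar g)/\eta$, which vanishes on $x_0$.

Let $\bar x$ be the average of $M_\zeta$. Suppose that there are a form $\chi$ with $0\leq\chi\leq\Omega$ and a vector $x'\in M$ such that $\zeta(x')\leq\eta/8$ and $\chi(x')>\eta+T\chi(\bar x)$. Then $\chi(\bar x)<2/T$. Let $c$ be the maximum of $\chi-4\zeta$ on $M$. We have $\eta/2\leq c\leq2$. Define
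$$\zeta'=\frac4\eta\,(4\zeta-\chi+c\bar g).$$
This form is nonnegative on $M$ and vanishes on some vector of $M$. Its values are at least those of $\zeta$ on $V$. The same holds on $M\setminus M_\zeta$, where the values of $4\zeta-\chi$ are at least $3\zeta-2$, hence at least $\zeta$. In particular $M_{\zeta'}\subseteq M_\zeta$, and $\zeta'$ satisfies the three conditions. Moreover, $\chi$ is at least $\eta/4$ on $M_{\zeta'}$, so that
$$|M_{\zeta'}|\leq\frac{8}{\eta T}|M_\zeta|\leq T^{-1/2}|M_\zeta|.$$
Finally, if $\zeta\leq b\Omega$, then $\zeta'\leq(4/\eta)(4b+2)\Omega$.

We replace $\zeta$ by $\zeta'$ as long as possible. Since $1\leq|M_\zeta|\leq N$, this happens at most $2r$ times. At the end, let $x\in M$ be a zero of $\zeta$, and set $\hat y=y+(8/\eta)\zeta$. Properties (a) and (b) are immediate. If $\hat y(x')<0$, then $\zeta(x')<\eta/8$ because $y(x')\geq-1$. This gives (c).
\end{proof}

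\subsection{Heavy and light parts}

By~\eqref{eq:am}, we can write
$$q=x+\bar w=\sum_{v\in V}\lambda_vv\qquad\mbox{with }\lambda_v\geq0.$$
We have $\bar g(q)=1$ and $\Omega(q)\leq3$. For $B\subseteq V$, let $q_B=\sum_{v\in B}\lambda_vv$. We give to each $v\in V$ the mass
$$\mu(v)=\lambda_v\Omega(v)+1/N,$$
so that $\mu(V)\leq4$. For $f\in F$ and $\theta>0$, define
$$H_\theta(f)=\{v\in V:\ \lambda_vf(v)>\theta\mu(v)f(q)\}\qquad\mbox{and}\qquad\lt_\theta(f,B)=f\big(q_{B\setminus H_\theta(f)}\big).$$
Note that $\mu(H_\theta(f))\leq1/\theta$. A form $f$ for which $\lt_\theta(f,V)$ is small is thus concentrated on a set of mass at most $1/\theta$.

We use the following standard lower tail bound. If $Y$ is a linear combination of independent Poisson variables with coefficients in $[0,b]$, then for $0<\delta<1$ we have
\begin{equation}\label{eq:chernoff}
\Pr\big[Y<(1-\delta)\E Y\big]\leq\exp\big(-\delta^2\,\E Y/(2b)\big).
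\end{equation}

A \emph{$\theta$-sample} of $B$ is the random point
$$p=\sum_{v\in B}\frac{Y_v\lambda_v}{\mu(v)\,\theta\log^3N}\,v,$$
where the $Y_v$'s are independent Poisson variables with means $\mu(v)\,\theta\log^3N$. Its \emph{support} is the set of the $v$'s with $Y_v>0$, and its expectation is $q_B$. This is a version of Maurey's empirical method~\cite{Pis81}. With probability at least $1-1/N$, we have
\begin{equation}\label{eq:see}
\lt_\theta(f,B)\leq2f(p)+\frac{f(q)}{\log N}\qquad\mbox{for all }f\in F.
\end{equation}
Indeed, there is nothing to prove unless the left-hand side exceeds $f(q)/\log N$. In that case we apply~\eqref{eq:chernoff} to the terms of $f(p)$ indexed by $B\setminus H_\theta(f)$, with $b=f(q)/\log^3N$ and $\delta=1/2$. The probability of failure is at most $\exp(-\log^2N/8)$ for each $f$.

\begin{lemma}[``Few dual colors account for the light parts'']\label{lem:local}
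Suppose that $\theta\mu(B)\leq8T^3\log^3N$. Then there is a set $I\subseteq\{1,\ldots,k\}$ of size $O(T^4)$ such that
$$\lt_\theta(f,B)\leq8r\Big(f(x)+\frac1k\sum_{j\in I}f(w_j)\Big)+\frac{f(q)}{\log N}\qquad\mbox{for all }f\in F.$$
\end{lemma}

\begin{proof}
Take $t=\lceil2\log_2N\rceil$ independent $\theta$-samples $p_1,\ldots,p_t$ of $B$, and let $b(f)=\min_af(p_a)$. By Markov's inequality, $b(f)>2f(q)$ has probability at most $2^{-t}$ for each $f$. The expected total size of the supports is $O(T^3\log^7N)$. We can therefore fix the samples so that they have at most $T^4$ terms in total, that they all satisfy~\eqref{eq:see}, and that $b(f)\leq2f(q)$ for all $f\in F$.

By Lemma~\ref{lem:sample}(a), the sum $f(q)=f(x)+\sum_jf(w_j)/k$ has at most $2r$ nonzero terms. One of its terms is thus at least $b(f)/(4r)$. For a set $I$ of indices, consider
$$\mathcal R_I=\big\{f\in F:\ b(f)>4rf(x)\mbox{ and }b(f)>4rf(w_j)/k\mbox{ for all }j\in I\big\}.$$
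It is a range of complexity $\lfloor T^4\rfloor+1+|I|$, and we have just seen that it is covered by the complement of $I$.

Start with $I=\varnothing$, and repeat $2r$ times the following step: use Lemma~\ref{lem:sample}(b) to find a cover of $\mathcal R_I$ disjoint from $I$, and add it to $I$. Each step multiplies the complexity by at most $6r+1$, so the complexity remains $O(T^4)$, and in particular at most $N$. The range only shrinks. A form belonging to the last range would be positive on $w_j$ for a new index $j$ at each of the $2r$ steps, which Lemma~\ref{lem:sample}(a) forbids. The last range is thus empty, and~\eqref{eq:see} gives the result.
\end{proof}

\subsection{Recombining the colors}

A pair $(\theta,e)$ is \emph{achievable} if there are coefficients $a_f\geq0$ such that, with $\Psi=\sum_{f\in F}a_ff$, we have
$$\hat y+\Psi\geq0,\qquad\Psi\leq\bar g+e\Omega,\qquad\sum_{f\in F}a_f\lt_\theta(f,V)\leq e.$$

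\begin{lemma}\label{lem:start}
The pair $(T^2,7\eta)$ is achievable.
\end{lemma}

\begin{proof}
We take $\Psi=\bar g$, written as the average of $G$. Only the last condition needs a proof. For $g\in G$, we have $g(q)=g(x)$. By~\eqref{eq:gm}, we have $\alpha(x)\geq-y(x)\geq1-\eta$. The average over $G$ of the nonnegative numbers $g(x)-1-\log g(x)$ is therefore $-\log\alpha(x)\leq2\eta$. Since $z-1-\log z\geq z/3$ for $z\geq4$, the forms with $g(x)>4$ contribute at most $6\eta$. Each other form $g$ satisfies
$$\lt_{T^2}(g,V)\leq4T^2\mu\big(\{v:\ g(v)>0\}\big).$$
As $G$ is $2\varepsilon$-sparse, these forms contribute at most $32T^2\varepsilon=o(1)$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\theta\geq T^2$ and $\eta\leq e\leq1$. If $(\theta,e)$ is achievable, then so is $(T\theta,200re)$.
\end{lemma}

\begin{proof}
Let $(a_f)$ and $\Psi$ achieve $(\theta,e)$. Note that $\Psi\leq2\Omega$.

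\medskip
\noindent{\bf Sparse versions of $\Psi$.} We use importance sampling, in the manner of~\cite{LS10}. Let $s=T\log^3N$, and let the $Y_f$'s be independent Poisson variables with means $sa_ff(\bar x)$. These means add up to at most $4s$. Define
$$\phi=5\eta\bar g+\sum_{f:\,Y_f>0}\frac{Y_f}{sf(\bar x)}f\qquad\mbox{and}\qquad B^\circ=\bigcup_{f:\,Y_f>0}H_\theta(f).$$
We have $\phi\geq0$ and $\E\phi\leq\Psi+5\eta\bar g$. We also have $\E\mu(B^\circ)\leq4s/\theta$, and by Chebyshev's inequality $\mu(B^\circ)\leq8s/\theta$ with probability $1-O(1/s)$.

We claim that $\hat y+\phi\geq0$ with probability at least $1-1/N$. It is enough to check the inequality on the vectors $x'\in M$ with $\hat y(x')<0$. Fix such a vector, and let $\chi$ be half the sum of the $a_ff$ over the forms with $f(x')>2Tf(\bar x)$. Lemma~\ref{lem:homog}(c) gives $\chi(x')\leq\eta+\chi(x')/2$, that is, $\chi(x')\leq2\eta$. The other forms thus contribute to $\phi(x')$ a sum $Y$ with $\E Y\geq-\hat y(x')-4\eta$ and with coefficients at most $2/\log^3N$. We need $Y\geq-\hat y(x')-5\eta$. This is trivial if $\E Y\leq\eta$. Otherwise it follows from $Y\geq(1-\eta)\E Y$, because $-\hat y(x')\leq1$. By~\eqref{eq:chernoff}, it fails with probability at most $\exp(-\eta^3\log^3N/4)$. A union bound over $M$ proves the claim.

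Take $\ell=\lceil\log^2N\rceil$ independent copies $(\phi_i,B_i^\circ)$, and set
$$h_i=\hat y+\phi_i\qquad\mbox{and}\qquad B_i=B_i^\circ\setminus\bigcup_{i'<i}B_{i'}^\circ.$$
Let $\mathcal G$ be the event that $h_i\geq0$ and $\mu(B_i^\circ)\leq8s/\theta$ for all $i$. Its probability is $1-o(1)$. Using the independence of the copies and the inequality $\Psi(q_B)\leq2\mu(B)$, we get
\begin{equation}\label{eq:out}
\E\,\phi_i(q_{V\setminus B_i})\leq5\eta+e+8\ell s/\theta\leq6e+o(1).
\end{equation}
Moreover, $\Psi(\bar w)\leq e$, $\Psi(x)\leq1+2e$, and $\hat y(x)\leq-1+\eta$. Hence
\begin{equation}\label{eq:small}
\E\,\phi_i(\bar w)\leq e,\qquad\E[\one_{\mathcal G}h_i(x)]\leq8e+o(1),\qquad\E\,h_i(q)=O(1).
\end{equation}

On the event $\mathcal G$, write $h_i=\sum_f\kappa_{if}f$ with $\kappa_{if}\geq0$, and define for $v\in V$
$$\rho_i(v)=\begin{cases}\phi_i(v)&\mbox{if }v\notin B_i,\\[2pt]\displaystyle\sum_{f:\,v\notin H_{T^2\theta}(f)}\kappa_{if}f(v)&\mbox{if }v\in B_i.\end{cases}$$
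Lemma~\ref{lem:local} applies to $B_i$ with the parameter $T^2\theta$. We multiply its inequalities by the $\kappa_{if}$'s and add them. Since $\hat y(w_j)\leq\Lambda$ for all $j$, we obtain
$$\sum_{v\in B_i}\lambda_v\rho_i(v)\leq8r\Big(h_i(x)+\phi_i(\bar w)+\frac{\Lambda|I|}{k}\Big)+\frac{h_i(q)}{\log N},$$
where $|I|/k=o(1)$. Together with~\eqref{eq:out} and~\eqref{eq:small}, this gives
\begin{equation}\label{eq:rho}
\E\Big[\one_{\mathcal G}\sum_{v\in V}\lambda_v\rho_i(v)\Big]\leq(72r+6)e+o(1).
\end{equation}

\medskip
\noindent{\bf Another inequality.} Fix an outcome in $\mathcal G$. Draw a $T\theta$-sample $p$ of $V$, and let $R$ be its support. Say that $f$ is \emph{hit in $B_i$} if $R$ meets $B_i\cap H_{T^2\theta}(f)$. This has probability at most $\log^3N/T$. Let $h_i'$ be the sum of the $\kappa_{if}f$ over the forms that are not hit in $B_i$, and define
$$y'=\frac1\ell\sum_{i=1}^\ell h_i'-\Big(1-\frac\eta\Lambda\Big)\hat y.$$

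We claim that $y'\in Q^*$ with probability $1-o(1)$. For $v\in V$, write $h_i'(v)=(1-X_i)h_i(v)$ with $X_i\in[0,1]$, where $X_i=0$ if $h_i(v)=0$. The $X_i$'s have expectation $o(1)$, and they are independent because the $B_i$'s are disjoint. By Hoeffding's inequality, their average exceeds the constant $\eta/\Lambda$ with probability $o(1/N)$. When it does not, we have $y'(v)\geq0$, since $h_i(v)\geq\hat y(v)\geq0$. The claim follows.

Let $\mathcal G'\subseteq\mathcal G$ be the event that moreover $y'\in Q^*$ and $p$ satisfies~\eqref{eq:see}, with $T\theta$ and $V$ in place of $\theta$ and $B$. Its probability is $1-o(1)$. Denote by $\bar\phi$ and $\bar\rho$ the averages of the $\phi_i$'s and of the $\rho_i$'s, and let $c=\bar\phi(\bar w)+\eta$. On $\mathcal G'$, define
$$\psi=y'+c\bar g=\frac1\ell\sum_{i=1}^\ell(h_i'-\hat y)+\frac\eta\Lambda\hat y+c\bar g.$$
Since $h_i'\leq h_i$, we have $y'\leq\bar\phi+\eta\Omega$, and thus $y'(\bar w)\leq c$. By~\eqref{eq:am}, we get $\psi\geq0$. Since $\hat y\geq-\bar g$ and $c\geq\eta$, we also have
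\begin{equation}\label{eq:psi}
\hat y+\psi\geq0\qquad\mbox{and}\qquad\psi\leq\bar\phi+\eta\Omega+c\bar g.
\end{equation}

The point of the construction is that $\psi$ is small on the sample. For $v\in R$, we have $h_i'(v)-\hat y(v)\leq\rho_i(v)$. This is clear if $v\notin B_i$. If $v\in B_i$, it holds because $\hat y(v)\geq0$ and because every form $f$ with $v\in H_{T^2\theta}(f)$ is hit in $B_i$. Therefore
$$\psi(v)\leq\bar\rho(v)+\eta\Omega(v)+c\bar g(v)\qquad\mbox{for all }v\in R.$$
The right-hand side is nonnegative and does not depend on the sample $p$. Taking the expectation first over $p$, and using~\eqref{eq:rho} and $\E c\leq e+\eta$, we get
$$\E[\one_{\mathcal G'}\psi(p)]\leq(72r+6)e+3\eta+(e+\eta)+o(1)\leq(72r+11)e+o(1).$$

\medskip
\noindent{\bf Averaging.} On $\mathcal G'$, write $\psi=\sum_fa_f'f$ with $a_f'\geq0$. By~\eqref{eq:see}, the number $\xi=\sum_fa_f'\lt_{T\theta}(f,V)$ is at most $2\psi(p)+\psi(q)/\log N$. Outside $\mathcal G'$, take $\psi=\bar g$, written as the average of $G$; then $\hat y+\psi\geq0$ and $\xi\leq1$. From~\eqref{eq:psi} and the last estimate, we obtain
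$$\hat y+\E\psi\geq0,\qquad\E\psi\leq\bar g+10e\Omega,\qquad\E\xi\leq(144r+22)e+o(1)\leq200re.$$
The pair $(\psi,\xi)$ always lies in the closed convex cone generated by the finitely many pairs $(f,\lt_{T\theta}(f,V))$. So does its expectation, which provides the required coefficients.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:colors}]
By Lemma~\ref{lem:start} and $r$ applications of Lemma~\ref{lem:step}, the pair $(\theta,7/20)$ is achievable with $\theta=T^{r+2}>N$. Every vector of $V$ has mass at least $1/N$, so all sets $H_\theta(f)$ are empty, and $\lt_\theta(f,V)=f(q)$. The corresponding form $\Psi$ satisfies therefore $\Psi(q)\leq7/20$. On the other hand, $\Psi(q)\geq\Psi(x)\geq-\hat y(x)\geq1-\eta$, a contradiction.
\end{proof}

\section{Complexity of vertex enumeration}\label{sec:complexity}

\subsection{When no bound is given}

\begin{proposition}\label{prop:nobound}
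For every $\gamma>0$, there is a randomized procedure that takes a system of $m$ rational inequalities describing a polytope and prints vertices of this polytope. If the polytope has $n$ vertices, the expected time until all of them are printed is $2^{O((m+n)^\gamma)}$ times a polynomial in the size of the system.
\end{proposition}

\begin{proof}
We may assume that $\gamma<1$. Run the algorithm of Proposition~\ref{prop:main} with the bounds $n'=1,2,4,\ldots$, interrupting a run if it finds more than $n'$ vertices. Its outputs are vertices even when the bound is wrong. A run with $n'\geq n$ misses a vertex with probability at most $2^{-n'}$, while the next run costs $2^{O(m^\gamma+n'^\gamma)}$ times a polynomial. The expected cost is thus within the stated bound.
\end{proof}

By polarity, Propositions~\ref{prop:main} and~\ref{prop:nobound} hold as well for the computation of the $n$ facets of the convex hull of $m$ rational points.

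\begin{remark}\label{rk:open}
The procedure of Proposition~\ref{prop:nobound} does not halt. Proposition~\ref{prop:main} shows that any upper estimate of the number of vertices that is polynomial in $m+n$ is enough to make it halt. We do not know how to compute such an estimate in a comparable time. (Guo and Jerrum~\cite{GJ26} proved that approximate counting of vertices is hard, with the time measured against the input alone.)

The analysis of a trial uses the number of missing vertices only through the condition $|M|\leq N$ in Proposition~\ref{prop:colors}. If that proposition were true without this condition, the same algorithm would decide whether a list of vertices is complete, within the same time bound. Our proof uses the condition in Lemmas~\ref{lem:sample}, \ref{lem:homog}, and~\ref{lem:step}.
\end{remark}

\subsection{Reductions}

The NP-completeness theorem for unbounded polyhedra~\cite{KBBEG08} suggests looking for a similar reduction for polytopes. The next proposition restricts the possible ones.

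\begin{proposition}
Suppose that a polynomial-time algorithm maps each CNF formula to a polytope, described by inequalities, and to a list of vertices of this polytope. Suppose that the list is complete if and only if the formula is unsatisfiable, and that the number of missing vertices is bounded by a polynomial in the size of the formula and in its number of satisfying assignments. Then, for every $\gamma>0$, {\sc Sat} has a randomized algorithm running in time $2^{O(s^\gamma)}$ on formulas of size $s$.
\end{proposition}

\begin{proof}
The theorem of Valiant and Vazirani~\cite{VV86} transforms a formula of size $s$, in randomized polynomial time, into a formula that is unsatisfiable if the original one is, and that otherwise has exactly one satisfying assignment with probability at least $s^{-O(1)}$. Apply the assumed reduction to the new formula. If this formula has exactly one satisfying assignment, the polytope has at most $s^c$ inequalities and vertices, for a constant $c$. Run the algorithm of Proposition~\ref{prop:main} with this bound and with the exponent $\gamma/c$, and accept as soon as it finds a vertex outside the list. An unsatisfiable formula is never accepted, and polynomially many repetitions accept a satisfiable one with probability at least $1/2$.
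\end{proof}

\end{document}
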